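# Approximating Maximum Planar Subgraph Beyond One Half

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for Maximum Planar Subgraph whose approximation ratio is a constant greater than 1/2. The best previous ratio was 4/9 + 1/747. The main step is a local search over diamonds that keeps a maximum triangular cactus available at all times. Its greedy version already achieves 17/36, and its ratio tends to 1/2 as the swaps grow. We also improve the ratio for Maximum Weight Outerplanar Subgraph from 2/3 to ln 2 − ε, and the unweighted ratio from 0.7 to 0.717.

## 1. Introduction

**Maximum Planar Subgraph** (MPS) asks for a planar subgraph of a given simple graph with as many edges as possible.

### Previous results

MPS is APX-hard [3], and a spanning tree gives ratio 1/3. In 1998, Călinescu, Fernandes, Finkler and Karloff [3] obtained 4/9 by computing a maximum triangular cactus with a matroid parity algorithm. This stood until 2024, when Călinescu and Uniyal [7] reached $4/9+1/747<0.446$. To my knowledge that is the best published ratio.

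For Maximum Outerplanar Subgraph, Călinescu, Kaul and Kudarzi [6] improved the ratio 2/3 of [3] to 7/10. For the weighted version, 2/3 follows from [4, 11], and [6] asks whether this can be beaten.

### New results

**Theorem 1.** There is an absolute constant $\varepsilon_0>0$ such that MPS has a deterministic polynomial-time $(1/2+\varepsilon_0)$-approximation algorithm.

The constant $\varepsilon_0$ is tiny and the exponent of the running time is huge. The numerical improvement comes from the next theorem. A *diamond* is $K_4$ minus an edge; it need not be an induced subgraph.

**Theorem 2.** For every integer $r\ge1$, MPS has a deterministic algorithm with running time $n^{O(2^r)}$ and ratio
$$\frac12-\frac1{18(r+1)}.$$
Every block of its output is an edge, a triangle or a diamond. For $r=1$ the ratio is $17/36>0.472$.

The proof also gives a sharp extremal bound.

**Corollary 3.** Every connected planar graph with $m\ge2$ edges has a subgraph with at least $m/2+1$ edges whose blocks are edges, triangles and diamonds.

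Călinescu and Fernandes [2] proved that blocks with at most $k$ vertices can capture a fraction of the edges tending to 1/2 as $k\to\infty$. Corollary 3 shows that the limit is attained at $k=4$.

The value 1/2 is a barrier for such structures. The graph $K_{2,n-2}$ has $2n-4$ edges, but every subgraph of it that is outerplanar, or has blocks of bounded size, has at most $n+O(1)$ edges. So the limiting ratio in Theorem 2 is optimal for algorithms with outputs of either kind, and Theorem 1 passes this barrier.

Our last result answers the question in [6] and improves that paper's main theorem.

**Theorem 4.** For every $\varepsilon>0$, Maximum Weight Outerplanar Subgraph has a polynomial-time $(\ln2-\varepsilon)$-approximation. The unweighted problem has a polynomial-time $0.717$-approximation.

### Method

We search over sets of diamonds and recompute the triangles exactly after each move. This is semi-local optimization in the sense of Duh and Fürer [9]. Local search with diamonds was proposed for MPS by Chalermsook, Schmid and Uniyal [8].

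The analysis uses the radical of Lovász's alternating form to describe which diamonds can be added without losing triangles. Suppose the current solution is well below half of the optimum. A planar exchange lemma then finds many diamonds of the optimal solution that can be added or swapped in. Swapping cannot continue for many rounds, so eventually a diamond is added. We then shorten this long sequence of exchanges to a single improving move of bounded size.

Sections 2–5 prove Theorem 2 and Corollary 3. Section 6 proves Theorem 1, and Section 7 proves Theorem 4.

Components can be treated separately, so the input $G=(V,E)$ is connected and has $n\ge3$ vertices. For a graph $A$, we write $|A|$ for its number of edges.

## 2. The core of a graph

Take an indeterminate $x_t$ for each triangle $t$ of $G$, and let $\mathbb F$ be the field they generate over $\mathbb Q$. Identify a *pair* $uv$ of vertices, adjacent or not, with the functional $\varphi\mapsto\varphi(v)-\varphi(u)$ on $\mathbb F^V$. Signs will not matter.

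A list of pairs is linearly independent exactly when it forms a forest. We write $\langle J\rangle$ for the span of $J$ and $\operatorname{rk}J$ for its dimension. A subspace spanned by pairs is *graphic*. A list of functionals is *independent on* a subspace $U$ if its restrictions to $U$ are linearly independent.

For graphic $S$, let $\nu(S)$ be the largest number of triangles $t_1,t_2,\dots$ of $G$ for which the sum $S+\langle t_1\rangle+\langle t_2\rangle+\cdots$ is direct. Such a family can be found in deterministic polynomial time by linear matroid parity [10, 14]. Put
$$\nu=\nu(0),\qquad \sigma=n-1-2\nu .$$
Thus $\nu$ is the number of triangles in a maximum triangular cactus.

Define an alternating form on $\mathbb F^V$ by
$$\Omega=\sum_{t=abc}x_t\,(ab)\wedge(ac).$$
Lovász [13] proved that, for pairs of rational vectors $(a_i,b_i)$, the generic rank of $\sum x_i\,a_i\wedge b_i$ is twice the largest number of pairs with linearly independent union.

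Let $S^\perp$ be the common kernel of $S$. By Lovász's theorem, the restriction of $\Omega$ to $S^\perp$ has rank $2\nu(S)$. Its radical
$$\operatorname{Rad}(S)=\{\varphi\in S^\perp:\Omega(\varphi,\psi)=0\text{ for all }\psi\in S^\perp\}$$
therefore has dimension $n-\dim S-2\nu(S)$.

**Lemma 5.** Let $S$ be graphic and let $J$ be a list of pairs. Then
$$\nu(S)-|J|\le\nu(S+\langle J\rangle)\le\nu(S).$$
Moreover, $J$ is independent on $\operatorname{Rad}(S)$ if and only if $J$ is independent modulo $S$ and $\nu(S+\langle J\rangle)=\nu(S)$.

*Proof.* Restricting a form to a hyperplane lowers its rank by at most two. This gives the inequalities.

The form is nondegenerate on $S^\perp/\operatorname{Rad}(S)$. So its rank is preserved on $L=S^\perp\cap\ker J$ exactly when $L+\operatorname{Rad}(S)=S^\perp$. This says that $J$ has the same rank on $\operatorname{Rad}(S)$ as on $S^\perp$. The latter is its rank modulo $S$. ∎

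Start with $K=0$, and add a pair to $K$ as long as doing so lowers $\nu(K)$. We call the resulting graphic subspace $K$ the **core**. It satisfies $\nu(K)=\nu-\dim K$. Put $N=\operatorname{Rad}(K)$.

For $\varphi\in N$, the functional $\Omega(\varphi,\cdot)$ vanishes on $K^\perp$, so it belongs to $K$. This defines a linear map $M:N\to K$. For any subspace $S\subseteq K$, graphic or not, put
$$N(S)=M^{-1}(S).$$

**Lemma 6.**

1. A pair vanishes on $N$ if and only if it lies in $K$.
2. The edges of any triangle of $G$ have rank at most one on $N$.
3. The map $M$ is onto, and $\dim N(S)=\sigma+1+\dim S$ for every subspace $S\subseteq K$.
4. If $S\subseteq K$ is graphic, then $\nu(S)=\nu-\dim S$ and $\operatorname{Rad}(S)=N(S)$.

*Proof.* (1) Pairs in $K$ vanish on $N$. A pair outside $K$ does not lower $\nu(K)$, so it is nonzero on $N$ by Lemma 5.

(2) Suppose two edges of $t$ are independent on $N$. By Lemma 5, they are independent modulo $K$ and $\nu(K+\langle t\rangle)=\nu(K)$. Adding $t$ to the corresponding family of triangles contradicts the definition of $\nu(K)$.

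(3) We have $\dim N=\sigma+1+\dim K$. The kernel of $M$ lies in $\operatorname{Rad}(0)$, which has dimension $\sigma+1$. Hence $M$ is onto and its kernel has dimension $\sigma+1$.

(4) Apply the lower bound of Lemma 5 from $0$ to $S$ and from $S$ to $K$. Since $\nu(K)=\nu-\dim K$, both bounds are tight. By definition $N(S)\subseteq\operatorname{Rad}(S)$, and the dimensions agree. ∎

## 3. The algorithm

A diamond consists of two triangles $abu$ and $abv$. Call $ab$ its *spine* and $au,av$ its *legs*. It is a *core diamond* if $ab\in K$. In that case, exchanging the roles of $a$ and $b$ does not change the legs as functionals on $N$.

For a set $X$ of core diamonds, let $S_X$ be the span of the spines, and let $\operatorname{legs}(X)$ be the list of all $2|X|$ legs. Call $X$ **admissible** if its spines are independent and $\operatorname{legs}(X)$ is independent on $N(S_X)$.

By Lemmas 5 and 6, $X$ is admissible exactly when its $3|X|$ spines and legs form a forest and $\nu(\langle X\rangle)=\nu-|X|$. So admissibility can be tested with one matroid parity computation. The form $\Omega$ is needed only in the analysis.

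**Algorithm $\mathcal A_r$.**

1. Compute the core and set $X=\emptyset$.
2. While there is an admissible $Y$ with $|Y|=|X|+1$ and $|Y\setminus X|\le2^r-1$, replace $X$ by $Y$.
3. Take the diamonds of $X$ together with $\nu-|X|$ triangles witnessing $\nu(\langle X\rangle)$. Add edges between different components until the graph is connected and spanning. Output this graph $A$.

The running time is $n^{O(2^r)}$. The chosen diamonds, triangles and edges span independent subspaces, so every cycle of $A$ lies within one of them. They are therefore the blocks of $A$, and $A$ is planar. With $d=|X|$,
$$|A|=(n-1)+2d+(\nu-d)=n-1+\nu+d. \tag{1}$$

## 4. The regions of an optimal solution

Fix a maximum planar subgraph $O$, drawn on the sphere. It is connected and spanning. Let $m=|O|$. By Euler's formula,
$$D:=3n-6-m=\sum_f(|f|-3),$$
where $|f|$ is the length of the boundary walk of the face $f$.

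Let $H$ be the spanning subgraph of $O$ formed by the edges that lie in $K$. Call the faces of $H$ **regions**. For a region $R$, define:

- $D_R$, the sum of $|f|-3$ over the faces of $O$ inside $R$;
- $Q_R$, the span of the restrictions to $N$ of the edges of $O$ inside $R$;
- $\partial R$, the set of edges of $H$ that separate $R$ from a different region.

Then $\sum_R D_R=D$. For a set $Z$ of regions, put $\partial Z=\bigcup_{R\in Z}\partial R$.

**Lemma 7.** We have $\dim Q_R\le D_R+1$. If equality holds, then every $ab\in\partial R$ lies in a triangle $abu$ of $O$ such that $au$ restricts to a nonzero element of $Q_R$.

*Proof.* In this proof all functionals are restricted to $N$, so the edges of $H$ are zero.

Triangulate the faces of $O$ inside $R$ with $D_R$ chords, allowing loops and parallel edges. Add the chords to $H$ one at a time, obtaining $H^+$. Suppose $p$ of them join different components when they are added. Then the span $C$ of all the chords has dimension at most $p$. Each other chord splits a face, so $R$ is divided into $D_R-p+1$ subregions.

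In any triangle of the triangulation, two sides not in $H^+$ are nonzero scalar multiples of each other modulo $C$. If the third side is in $H^+$, this holds because the three sides sum to zero. Otherwise the triangle is a face of $O$, and it follows from Lemma 6(1) and (2).

The triangles of a subregion are connected through edges not in $H^+$. So the edges inside one subregion are all nonzero scalar multiples of each other modulo $C$. This gives
$$\dim Q_R\le p+(D_R-p+1).$$

Now let $ab\in\partial R$, and let $f$ be its incident face of $O$ inside $R$. If $|f|\ge4$, choose the triangulation so that one triangle has both $ab$ and a chord as sides. Its third side vanishes modulo $C$, and hence so does every edge inside its subregion. The bound then improves to $D_R$.

In the case of equality, $f$ is therefore a triangle $abu$. If $au\in K$, then all three sides are in $H$. That would give $R=f$ and $Q_R=0$, contrary to equality. So $au$ lies inside $R$ and is nonzero on $N$. ∎

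Call $R$ **full** if $\dim Q_R=D_R+1$.

Choose a generic vector $q_R\in\langle\partial R\rangle\subseteq K$ for each region. Let $q(Z)$ be the span of the $q_R$ with $R\in Z$. For a forest $\Delta\subseteq H$, put
$$h_\Delta(W)=|W|-\operatorname{rk}(\Delta\cup\partial W).$$

Rado's theorem [15], in its deficiency form, says that the largest independent partial transversal of vector sets $E_1,\dots,E_p$ has size $\min_I\bigl(p-|I|+\operatorname{rk}\bigcup_{i\in I}E_i\bigr)$. By multilinearity of determinants, this is also the rank of generic vectors chosen from the spans $\langle E_i\rangle$. Applying this modulo $\langle\Delta\rangle$ gives
$$|Z|-\dim\bigl(\langle\Delta\rangle+q(Z)\bigr)=\max_{W\subseteq Z}h_\Delta(W). \tag{2}$$
Since $\mathbb F$ is infinite, one choice of the $q_R$ satisfies (2) for all the finitely many $\Delta$ and $Z$. Fix such a choice.

The next lemma says that when there are more regions than dimensions, two regions can be replaced by one edge between them.

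**Lemma 8 (planar exchange).** Let $Z$ be a set of regions and let $\Delta\subseteq H$ be a forest disjoint from $\partial Z$. Suppose that
$$|Z|-\dim(\langle\Delta\rangle+q(Z))\ge2 .$$
Then there are distinct $R_1,R_2\in Z$ and an edge $e\in\partial R_1\cap\partial R_2$ such that $e\notin\langle\Delta\rangle$ and
$$\langle\Delta+e\rangle+q(Z\setminus\{R_1,R_2\})=\langle\Delta\rangle+q(Z).$$

*Proof.* Let $Z^*\subseteq Z$ be an inclusion-minimal maximizer of $h_\Delta$, with value $h^*\ge2$. In particular $|Z^*|\ge2$. Call an edge *shared* if it separates two regions of $Z^*$.

**Step 1: some shared edge is not spanned by $\Delta$.**

Suppose that all $s$ shared edges are spanned by $\Delta$. Let $\Gamma$ be the plane dual of $\Delta\cup\partial Z^*$. The regions of $Z^*$ give distinct vertices of $\Gamma$; colour these black and the others white. Then:

- shared edges join two black vertices;
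- the other edges of $\partial Z^*$ join a black and a white vertex;
- edges of $\Delta$ have only white ends.

Since $H$ is simple, every cut of $\Gamma$ has at least three edges. In particular, all degrees are at least three.

Since $\Delta$ is a forest, $\Gamma-\Delta$ is connected. Each shared edge closes a cycle with $\Delta$, so it is a bridge of $\Gamma-\Delta$. Deleting the shared edges as well therefore leaves $s+1$ components.

Consider such a component $C$. Let it have $z_C$ black vertices, $w_C$ white vertices and $u_C$ edges. Let it contain $j_C$ ends of shared edges and $a_C$ ends of edges of $\Delta$. Counting degrees gives
$$3z_C\le u_C+j_C,\qquad 3w_C\le u_C+a_C.$$
With $y_C=2j_C+a_C$, it follows that $2z_C+w_C-u_C\le\lfloor y_C/3\rfloor$.

By Euler's formula, $\operatorname{rk}(\Delta\cup\partial Z^*)=|E(\Gamma)|-|V(\Gamma)|+1$. Hence
$$h^*=\sum_C(2z_C+w_C-u_C-1)-|\Delta|\le\sum_C\bigl(\lfloor y_C/3\rfloor-1\bigr)-|\Delta|.$$

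If $s=0$, there is one component and $y_C=2|\Delta|$, so $h^*<0$.

If $s\ge1$, every component has $j_C\ge1$ and $j_C+a_C\ge3$, so $y_C\ge4$. Every integer $y\ge4$ satisfies $\lfloor y/3\rfloor-1\le y/2-2$. Therefore
$$h^*\le\tfrac12(4s+2|\Delta|)-2(s+1)-|\Delta|=-2.$$
Both cases contradict $h^*\ge2$.

**Step 2: any such edge works.**

Let $e\notin\langle\Delta\rangle$ separate $R_1,R_2\in Z^*$. We claim that
$$h_{\Delta+e}(W)\le h^*-2\quad\text{for all }W\subseteq Z^*\setminus\{R_1,R_2\}. \tag{3}$$

By minimality, $h_\Delta(W)\le h^*-1$. So (3) can fail only if $h_\Delta(W)=h^*-1$ and $e$ closes a cycle with edges of $\Delta\cup\partial W$. This cycle separates $R_1$ from $R_2$. It splits $Z^*\setminus W$ into nonempty sets $W_1$ and $W_2$, one on each side.

After the cycle is contracted, the two sides of $H$ share only one vertex. Rank is then additive across the two sides, and it remains so after the rest of $\Delta\cup\partial W$ is contracted. Thus
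$$h_\Delta(W\cup W_1)+h_\Delta(W\cup W_2)=h_\Delta(W)+h_\Delta(Z^*)=2h^*-1.$$
By minimality, each term on the left is at most $h^*-1$. This contradiction proves (3).

Let $U=\langle\Delta\cup\partial Z^*\rangle$, which has dimension $|Z^*|-h^*$. Both
$$\langle\Delta\rangle+q(Z^*)\quad\text{and}\quad\langle\Delta+e\rangle+q(Z^*\setminus\{R_1,R_2\})$$
are contained in $U$. By (2) and (3), both have dimension at least $|Z^*|-h^*$. So both equal $U$. Adding $q(Z\setminus Z^*)$ finishes the proof. ∎

## 5. Analysis of the local search

For a set $Z$ of full regions, let $B(Z)$ be the list obtained by joining one basis of $Q_R$ for each $R\in Z$. Unions of lists below keep repetitions.

**Lemma 9.** Let $S\subseteq K$ be graphic, let $J$ be a list of pairs, and let $Z$ be a set of full regions. If $J\cup B(Z)$ is independent on $N(S+q(Z))$, then $J$ is independent on $N(S)$.

*Proof.* Let $U$ be the common kernel of $J\cup B(Z)$ in $N$. The list is independent on $N$. So for a subspace $T\subseteq K$, it is independent on $N(T)$ exactly when $U+N(T)=N$, that is, when $M(U)+T=K$.

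Choose $Z_0\subseteq Z$ so that the $q_R$ with $R\in Z_0$ form a basis of $K$ modulo $M(U)+S$. By multilinearity, some edges $e_R\in\partial R$, for $R\in Z_0$, also form such a basis. Let $S'$ be the graphic space spanned by $S$ and these edges. Then $J\cup B(Z)$ is independent on $N(S')$.

Lemma 7 gives a triangle $t_R$ containing $e_R$ and another edge $\ell_R$ that restricts to a nonzero element of $Q_R$. So $J$ together with the $\ell_R$ is independent on $N(S')=\operatorname{Rad}(S')$.

By Lemma 5, the pairs in $J$, the $e_R$ and the $\ell_R$ are jointly independent modulo $S$, and
$$\nu\Bigl(S+\langle J\rangle+\sum_{R\in Z_0}\langle t_R\rangle\Bigr)=\nu(S')=\nu(S)-|Z_0|.$$
Adding the triangles $t_R$ to a witnessing family shows that $\nu(S+\langle J\rangle)\ge\nu(S)$. Lemma 5 now shows that $J$ is independent on $\operatorname{Rad}(S)=N(S)$. ∎

Call a core diamond **real** if its spine is an edge of $H$ separating two full regions $R_1,R_2$, and its legs restrict to nonzero elements of $Q_{R_1}$ and $Q_{R_2}$ respectively.

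An **augmentation** of an admissible set $X$ is an admissible set $Y$ with $|Y|=|X|+1$ and $S_Y\supseteq S_X$. Its *size* is $|Y\setminus X|$.

**Lemma 10.** Let $X$ be admissible, and suppose that $g:=\sigma-D-2|X|\ge2$. Then one of the following holds.

(a) $X$ has an augmentation of size one.

(b) There is a set $X^+\supseteq X$ of core diamonds whose spines lie in $S_X$ and whose legs are independent on $N(S_X)$. It contains an admissible set $X'$ with $S_{X'}=S_X$ that has $\lfloor g/2\rfloor$ more real diamonds than $X$.

*Proof.* Write $S=S_X$. Choose an inclusion-maximal set $Z$ of full regions such that
$$\operatorname{legs}(X)\cup B(Z)\text{ is independent on }N(S+q(Z)). \tag{4}$$
The empty set satisfies (4), so $Z$ exists. Let $U$ be the common kernel of this list in $N(S+q(Z))$. By Lemma 6(3),
$$\dim U=\sigma+1+\dim(S+q(Z))-2|X|-|Z|-\sum_{R\in Z}D_R .$$

For $R\notin Z$, the space $Q_R$ has rank at most $D_R$ on $U$. Otherwise $R$ would be full and could be added to $Z$. A function in $N$ that is killed by every $Q_R$ is killed by every edge of $O$, so it is constant. Hence
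$$\dim U\le1+\sum_{R\notin Z}D_R.$$
Combining the last two displays gives
$$|Z|-\dim(S+q(Z))\ge g. \tag{5}$$

Let $\Delta$ be the set of spines of the real diamonds in $X$. By (4), the two regions of such a diamond are outside $Z$. Thus $\Delta$ is disjoint from $\partial Z$. Also, (5) remains true with $\langle\Delta\rangle$ in place of $S$.

Apply Lemma 8 repeatedly, each time adding $e$ to the forest and deleting its two regions. The forest stays disjoint from the boundaries of the remaining regions, and the quantity in the hypothesis falls by exactly two. So we can apply the lemma $j=\lfloor g/2\rfloor$ times.

This gives edges $e_1,\dots,e_j$, independent modulo $\langle\Delta\rangle$, and sets $Z\supset Z_1\supset\dots\supset Z_j$ with
$$S+\langle e_1,\dots,e_i\rangle+q(Z_i)=S+q(Z)\qquad(1\le i\le j).$$

By Lemma 7, the two regions deleted at step $i$ supply two triangles on $e_i$. Their legs are independent by (4), so the triangles are distinct and form a real diamond $\delta_i$. Again by (4), the list
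$$\operatorname{legs}(X)\cup\operatorname{legs}(\delta_1,\dots,\delta_i)\cup B(Z_i)$$
is independent on $N(S+q(Z))$. Lemma 9 therefore shows that
$$\operatorname{legs}(X)\cup\operatorname{legs}(\delta_1,\dots,\delta_i)\text{ is independent on }N(S+\langle e_1,\dots,e_i\rangle). \tag{6}$$

Suppose some $e_i$ is outside $S$, and take the first one. By (6), $X\cup\{\delta_i\}$ is admissible, which gives (a).

Otherwise put $X^+=X\cup\{\delta_1,\dots,\delta_j\}$. The real diamonds of $X^+$ have independent spines. Extend them, using diamonds of $X$, to a set $X'$ whose spines form a basis of $S$. By (6), this gives (b). ∎

The sets $X$ and $X'$ may differ in linearly many diamonds. The next lemma shows that a short augmentation needs only a few of these changes.

**Lemma 11.** In case (b), if $X'$ has an augmentation of size at most $s$, then $X$ has one of size at most $2s+1$.

*Proof.* Let $Y$ be the augmentation of $X'$. Then $|Y\setminus X^+|\le s$. Both $\operatorname{legs}(Y)$ and $\operatorname{legs}(X^+)$ are independent on $N(S_Y)$, since $N(S_Y)\supseteq N(S_X)$.

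Extend $\operatorname{legs}(Y)$ to a maximal sublist of $\operatorname{legs}(Y\cup X^+)$ that is independent on $N(S_Y)$. This sublist has at least $2|X^+|$ members, so it omits at most $2s$ legs. Let $Y^+$ be the set of diamonds that keep both legs. Then $Y\subseteq Y^+$, the spines of $Y^+$ span $S_Y$, and $|X\setminus Y^+|\le2s$.

Extend $X\cap Y^+$ to a set $Y'\subseteq Y^+$ whose spines form a basis of $S_Y$. Then $Y'$ is admissible and has $|X|+1$ members. At least $|X|-2s$ of them belong to $X$. ∎

**Proof of Theorem 2.** Let $X$ be the final set of $\mathcal A_r$. Put $d=|X|$ and $g=\sigma-D-2d$. We claim that
$$g\le 2d/r+1. \tag{7}$$

We may assume $g\ge2$. Starting from $X$, apply Lemma 10 up to $r$ times, passing to $X'$ whenever (b) holds. This does not change $d$ or $g$.

Suppose (a) occurs at application $i\le r$. Using Lemma 11 $i-1$ times gives an augmentation of $X$ of size at most $2^i-1$. This contradicts termination of the algorithm. So (b) occurs $r$ times, and the last set has at least $r\lfloor g/2\rfloor$ real diamonds among its $d$ members. This proves (7).

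By (1) and the definitions of $\sigma$, $g$ and $D$,
$$2|A|=3(n-1)-\sigma+2d=m+3-g.$$
Consequently
$$|A|\ge \frac m2+1-\frac dr. \tag{8}$$

The 4/9 theorem of [3] states that $n-1+\nu\ge4m/9$. By (1), this gives $d\le|A|-4m/9$. Substituting in (8) yields $(r+1)|A|\ge rm/2+4m/9$, which is the claimed ratio. ∎

**Proof of Corollary 3.** Apply (8) to the planar graph itself with $r=n$. Since $3d\le n-1$, we have $d/r<1/2$. As $2|A|$ is an integer, $2|A|\ge m+2$. ∎

## 6. Passing one half

We now improve the output $A$ by a linear number of edges whenever its ratio is close to 1/2. This requires large blocks. Ours are built on two poles and generalize the spruces of Călinescu, Fernandes, Kaul and Zelikovsky [5]. The algebraic notation is not used in this section. Graphs with $n<240$ are solved by brute force.

### 6.1 Reduction to a profit problem

Choose a spanning tree $T$ of $A$ that is a star in each block, and root it. Every other edge of $A$ closes a triangle with two tree edges. Each tree edge lies in at most two of these triangles.

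Let $w(v)$ be one plus the number of these triangles that contain the parent edge of $v$. The root has $w=1$. Then
$$w(v)\in\{1,2,3\},\qquad w(V)=2|A|-n+2. \tag{9}$$
Define the *profit* of a subgraph $B$ by $\pi(B)=|B|-w(V(B))$.

**Lemma 12.** From a planar subgraph $B\subseteq G$ we can construct a planar subgraph with at least $|A|+\pi(B)$ edges.

*Proof.* For each $v\in V(B)$, delete from $A$ its parent edge and the non-tree edges whose triangles use that edge. This deletes at most $w(V(B))$ edges. The remaining components have the same vertex sets as the remaining subtrees of $T$. Only the top vertex of such a subtree can belong to $B$. Adding $B$ therefore preserves planarity and adds $|B|$ new edges. ∎

**Lemma 13.** There are an absolute constant $\beta>0$ and a polynomial-time algorithm with the following property. Let $n\ge240$ and $w:V\to\{1,2,3\}$. If $G$ has a spanning planar subgraph $O$ with $\pi(O)\ge n/2$, the algorithm finds a planar subgraph of profit at least $\beta n$.

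**Proof of Theorem 1, given Lemma 13.** Fix $r$ with $1/(18(r+1))\le\beta/6$. Run $\mathcal A_r$, apply Lemmas 13 and 12, and keep the better of the two solutions.

If $|A|\ge0.55m$, we are done. Otherwise, (9) and $m\le3n$ give
$$\pi(O)=m-2|A|+n-2\ge0.7n-2\ge n/2.$$
The second solution then has at least $(1/2-\beta/6)m+\beta n\ge(1/2+\beta/6)m$ edges. Take $\varepsilon_0=\min(0.05,\beta/6)$. ∎

### 6.2 Proof of Lemma 13

We use two standard consequences of Euler's formula. Let $U$ be a vertex set of a planar graph, and consider disjoint connected vertex sets outside $U$.

- **(P1)** At most $2|U|$ of the sets have three or more neighbours in $U$. The numbers of their neighbours in $U$ sum to at most $6|U|$.
- **(P2)** For the sets with exactly two neighbours in $U$, the distinct neighbour pairs form a planar graph on $U$. In particular, there are at most $3|U|$ such pairs.

Both follow by contracting each set. For (P1), use that a simple bipartite planar graph has at most twice as many edges as vertices.

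**Many small profitable pieces exist.** By Lipton and Tarjan [12], one can delete $O(n/\sqrt\ell)$ vertices of a planar graph so that all components have at most $\ell$ vertices. Also delete the at most $6n/\ell$ vertices of degree above $\ell$. For a sufficiently large absolute constant $\ell$, this gives a set $S$ with $|S|\le n/200$ such that every component of $O-S$ has at most $\ell$ vertices and meets at most $\ell^2$ edges of $O$. Put $L=28\ell^2$.

Call a planar subgraph of $G$ a **piece** if it has at most $L$ vertices and profit at least one.

Define the *value* of a component $C$ of $O-S$ as the number of edges of $O$ meeting $C$, minus $w(C)$. The values sum to at least $n/2-3|S|$. Form groups of components as follows.

- A component with $j\ge3$ neighbours in $S$ forms a group by itself if its value exceeds $3j$. Otherwise discard it. By (P1), the discarded value is at most $18|S|$.
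- Among the other components, discard those of nonpositive value and sort the rest by neighbourhood. Within each class, repeatedly form a minimal group of total value at least 7. Such a group has at most seven components. By (P2) there are at most $4|S|+1$ classes, and each leaves value at most 6 ungrouped.

The groups have total value at least $n/2-45|S|-6\ge n/4$. Each has value at most $7\ell^2$, so there are at least $n/L$ groups.

The edges meeting a group form a piece, which we call a *reference piece*. Its *body* is the union of the components in the group, and its *rim* is their neighbourhood in $S$. Bodies are pairwise disjoint and avoid all rims. Every body contains a connected set adjacent to the whole rim.

**The algorithm.** It builds two planar graphs and returns the more profitable one. All pieces can be enumerated in polynomial time.

*Stage 1.* Start with the empty graph $B_1$. While some piece has at most one vertex in $B_1$, add it. Suppose $n_1$ pieces are added. Then $B_1$ is planar and $\pi(B_1)\ge n_1$. Put $U=V(B_1)$.

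*Stage 2.* For distinct $a,b\in U$, an *$ab$-piece* is a piece $P$ such that $V(P)\cap U=\{a,b\}$, the edge $ab$ is not in $P$, and $P+ab$ is planar. Start with the empty graph $B_2$ and an edgeless auxiliary forest $F$ on $U$. Repeat the following.

1. For each pair $a,b$ in different components of $F$, greedily find a maximal family of $ab$-pieces whose vertex sets outside $U$ are pairwise disjoint and avoid $V(B_2)$.
2. If no family is nonempty, stop. Otherwise add a largest family to $B_2$ and add its pair $ab$ to $F$.

The graph $B_2\cup F$ is obtained by gluing planar graphs along edges of a forest, so it is planar. If $n_2$ pieces are added in total, then $\pi(B_2)\ge n_2$.

**Analysis.** Let $U'=U\cup V(B_2)$, so that $|U'|\le L(n_1+n_2)$. Discard each reference piece whose body meets $U'$ or whose rim has at least three vertices in $U'$. By (P1), at most $3|U'|$ are discarded.

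Since Stage 1 stopped, each remaining reference piece has at least two vertices in $U$. So it has exactly two vertices in $U'$, and both lie in $U$ and in its rim. Let $\mu(ab)$ count the remaining reference pieces with pair $ab$. By (P2), the pairs that occur form a planar graph on $U$. Those with $\mu(ab)=1$ account for at most $3|U|$ pieces.

Consider a pair with $\mu(ab)\ge2$. Each of its reference pieces is an $ab$-piece, because the body of another one supplies an $a$–$b$ path in $O$ that is internally disjoint from it. These pieces avoid $V(B_2)\setminus U$ throughout Stage 2.

A vertex outside $U$ lies in at most two of them. Otherwise it would be in three rims, and together with $a$, $b$ and the three bodies it would give a $K_{3,3}$ minor of $O$. A maximal family for $ab$ must meet each of these reference pieces outside $U$. So every family computed for $ab$ has at least $\mu(ab)/(2L)$ members.

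It follows that $a$ and $b$ eventually become connected in $F$, and that every family chosen up to that time has at least $\mu(ab)/(2L)$ members.

For $\theta>0$, let $F_\theta$ consist of the edges of $F$ whose families have at least $\theta$ members. Every pair with $\mu(ab)\ge\max(2,2L\theta)$ lies within a component of $F_\theta$. By planarity there are at most $3|F_\theta|$ such pairs. Integrating over $\theta$ gives
$$\sum_{\mu(ab)\ge2}\mu(ab)\le6Ln_2.$$

Counting all reference pieces, we obtain
$$n/L\le3|U'|+3|U|+6Ln_2\le18L\max(n_1,n_2).$$
This proves Lemma 13 with $\beta=1/(18L^2)$, and completes the proof of Theorem 1. ∎

## 7. Outerplanar subgraphs

This section uses a different local search. Its potential is inspired by the witness trees of Byrka, Grandoni, Rothvoß and Sanità [1] and their use by Traub and Zenklusen [16].

Now $w$ denotes nonnegative edge weights, with maximum $w_{\max}>0$. For a connected graph $A$ with spanning tree $T$, let $d_T(e)$ be the number of edges on the tree path between the ends of $e$. Define
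$$\Phi(A,T)=\sum_{e\in A}\frac{w(e)}{d_T(e)}.$$

Fix $\varepsilon>0$. By [2], there is $k=k(\varepsilon)$ such that every weighted outerplanar graph has a subgraph with at least a $1-\varepsilon$ fraction of its weight and with blocks of at most $k$ vertices. Apply this to an optimal solution, and add bridges from $G$ to make the result connected and spanning. Call this graph $O'$.

**The algorithm.** Maintain a connected spanning outerplanar subgraph $A$ and a spanning tree $T$ of it, starting with $A=T$. A move chooses:

- a connected outerplanar subgraph $P\subseteq G$ with at most $k$ vertices;
- a spanning tree $T_P$ of $P$;
- a set $R\subseteq T$ of $|T_P|$ edges such that $(T\setminus R)\cup T_P$ is a spanning tree.

The move deletes every edge of $A$ whose tree path meets $R$, adds $P$, and uses the new tree. After the deletion, each component contains exactly one vertex of $P$. So the result is outerplanar.

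Perform moves as long as one increases $\Phi$ by at least $\varepsilon w_{\max}/n$. Since $\Phi\le2nw_{\max}$, this takes polynomial time.

**Lemma 14.** At termination, $w(A)\ge\Phi(O',T')-\varepsilon w_{\max}$ for every spanning tree $T'$ of $O'$.

*Proof.* For $f\in T$, let $c(f)$ be the sum of $w(e)/d_T(e)$ over the edges $e\in A$ whose tree paths contain $f$. Then $c(T)=w(A)$. Edges that survive a move keep their tree paths. So a move increases $\Phi$ by at least $\Phi(P,T_P)-c(R)$.

Let $P_i$ be the blocks of $O'$, and put $T_i=T'\cap P_i$. Extend $T_i$ greedily to a spanning tree, scanning the edges of $T$ in decreasing order of $c$. Let $R_i$ be the set of rejected edges. With $T_{>\theta}=\{f\in T:c(f)>\theta\}$, we have
$$|R_i\cap T_{>\theta}|=\dim\bigl(\langle T_i\rangle\cap\langle T_{>\theta}\rangle\bigr).$$
The spaces $\langle T_i\rangle$ are independent, so these numbers sum to at most $|T_{>\theta}|$. Integrating over $\theta$ gives $\sum_ic(R_i)\le w(A)$. Now sum the stopping condition over the fewer than $n$ moves $(P_i,T_i,R_i)$. ∎

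**Proof of Theorem 4.** We choose $T'$ at random. Include all bridges of $O'$. In each other block, include one outer edge and root the tree of inner faces at the face containing it. An inner face of length $p+1$ then has one parent edge and $p$ child edges. Independently for each face, omit a uniformly random child edge and include the others.

This gives a spanning tree. The tree distance of an omitted edge is $p-1$ plus that of the parent edge.

We claim that every edge $e$ of $O'$ satisfies
$$\mathbb E\,x^{d_{T'}(e)}\ge\frac{x}{2-x}\qquad(0\le x\le1).$$
This is clear for bridges and root edges. For a child edge, induction gives the lower bound
$$\frac{p-1}{p}\,x+\frac{x^{p-1}}p\cdot\frac{x}{2-x}.$$
This is at least $x/(2-x)$ by Bernoulli's inequality $x^{p-1}\ge1-(p-1)(1-x)$, which proves the claim. Multiplying by $x^{j-1}$ and integrating gives
$$\mathbb E\,\frac1{j+d_{T'}(e)}\ge\lambda_j:=\int_0^1\frac{x^j}{2-x}\,dx,$$
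where $\lambda_0=\ln2$, $\lambda_1=2\ln2-1$ and $\lambda_2=4\ln2-5/2$.

*Weighted case.* Taking $j=0$ and using Lemma 14 gives
$$w(A)\ge(\ln2)\,w(O')-\varepsilon w_{\max}\ge(\ln2-2\varepsilon)\,\mathrm{OPT}.$$
Rescaling $\varepsilon$ proves the first statement.

*Unweighted case.* Let $O'$ have $t$ triangular, $s$ quadrilateral and $u$ longer inner faces. Then
$$|O'|=n-1+t+s+u,\qquad n-1\ge t+2s+3u.$$
Count the tree edges and the one omitted edge of each face. Lemma 14 then gives
$$|A|\ge n-1+\lambda_1t+\lambda_2s-\varepsilon.$$

An outerplane graph with $t$ triangular inner faces contains a triangular cactus with at least $t/2$ triangles [6]. So a maximum triangular cactus of $G$, completed by bridges, has at least $n-1+t/2$ edges.

Return the better of these two solutions. Averaging their bounds with weights $0.56$ and $0.44$ shows that it has at least
$$n-1+0.4363\,t+0.1526\,s-\varepsilon$$
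edges. Since $0.2825(n-1)\ge0.2825\,t+0.565\,s+0.8475\,u$, this is at least $0.7175\,|O'|-\varepsilon$. For sufficiently small $\varepsilon$, the ratio is at least $0.717$. ∎
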